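# Heights, periodic reduction and the dynamical Mordell–Lang conjecture for rational surface maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how often an orbit of a rational surface map can return to a curve. We prove the dynamical Mordell–Lang conjecture for every rational self-map of a smooth complex projective surface with large topological degree, unless an iterate is birationally conjugate to a map defined over $\overline{\mathbf Q}$. No condition is imposed on the indeterminacy set or the critical set. The result follows from a theorem over function fields, where the conjecture is proved for all orbits of unbounded height. The main step converts two returns to a curve into a place at which the reduced orbit is periodic and avoids indeterminacy.

## 1. Introduction

Let $f:X\dashrightarrow X$ be a dominant rational self-map of a smooth projective surface in characteristic zero, and let $\operatorname{Ind}(f)$ be its indeterminacy set. A point $x\in X$ has a *well-defined orbit* if none of the points $x_n:=f^n(x)$, $n\ge 0$, lies in $\operatorname{Ind}(f)$. We say that such an orbit has the *Mordell–Lang property* if, for every closed subset $V\subset X$, the set
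$$
\{n\geq 0: x_n\in V\}
$$
is the union of a finite set and finitely many arithmetic progressions. The dynamical Mordell–Lang conjecture predicts that every well-defined orbit has this property. It is due to Ghioca and Tucker [GT09], and the form for rational maps is stated in [Xie23].

For an ample divisor $H$ on $X$, the *first dynamical degree* of $f$ is
$$
\lambda_1(f):=\lim_{n\to\infty}(f^{n*}H\cdot H)^{1/n}.
$$
The *topological degree* $\lambda_2(f)$ counts the preimages of a general point. This paper concerns maps with *large topological degree*, meaning $\lambda_2(f)>\lambda_1(f)$. The simplest form of our result is as follows.

**Theorem 1.1.** *Let $f$ be a rational self-map of a smooth complex projective surface with large topological degree. Suppose that no iterate of $f$ is birationally conjugate to a map defined over $\overline{\mathbf Q}$. Then every well-defined orbit of $f$ has the Mordell–Lang property.*

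The basic precedent is the theorem of Bell, Ghioca and Tucker [BGT10] for étale endomorphisms. They reduce the orbit modulo a prime, where it becomes periodic, and interpolate the dynamics near the resulting cycle. For a general rational map this method meets two obstacles. The reduced orbit may run into $\operatorname{Ind}(f)$, and then it need not be periodic at all. It may also run into the critical set, and then interpolation fails. The second obstacle is present at *every* prime if the orbit itself returns infinitely often to a critical curve.

We overcome both obstacles by using places of a function field. Let $k$ be an algebraically closed field of characteristic zero and let $K=k(B)$ be the function field of a smooth projective curve. The height of a point in $\mathbf P^d(K)$ measures the degree of the corresponding map $B\to\mathbf P^d$. Our main result is the following.

**Theorem 1.2.** *Let $X$ be a smooth projective surface over $K$, and let $f:X\dashrightarrow X$ have large topological degree. Suppose that $x\in X(K)$ has a well-defined orbit of unbounded height. Then:*

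1. *the orbit has the Mordell–Lang property;*
2. *if the orbit is Zariski dense, it meets every curve in a finite set.*

A dense orbit of bounded height comes from the constant field, as we show in §7. This gives a more precise version of Theorem 1.1.

**Theorem 1.3.** *Let $f$ be a rational self-map of a smooth complex projective surface $X$ with large topological degree. Suppose that a well-defined orbit of $f$ fails to have the Mordell–Lang property. Then there exist*

- *a surface $M$ and a rational map $\sigma:M\dashrightarrow M$, both defined over $\overline{\mathbf Q}$, and*
- *a birational map $e:M_{\mathbf C}\dashrightarrow X$,*

*such that $e$ conjugates $\sigma$ to an iterate of $f$ and sends a point of $M(\overline{\mathbf Q})$ to a point of the orbit.*

The purely arithmetic case isolated by Theorem 1.3 is not settled here.

Theorem 1.2 also yields a Skolem–Mahler–Lech theorem for nonlinear recurrences with denominators.

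**Corollary 1.4.** *Let $R\in\mathbf C(t)(y_0,y_1)$ have degree $p$ in $y_0$ and degree $q$ in $y_1$, where $p\ge q+2$. Let $(u_n)\subset\mathbf C(t)$ satisfy $u_{n+2}=R(u_n,u_{n+1})$, with the denominator of $R$ never vanishing. If the degrees of the $u_n$ are unbounded, then $\{n:u_n=0\}$ is the union of a finite set and finitely many arithmetic progressions.*

Indeed, the self-map $(y_0,y_1)\mapsto(y_1,R)$ of $\mathbf P^1\times\mathbf P^1$ has topological degree $p$. Its first dynamical degree is at most the positive root of $s^2=qs+p$, and this root is less than $p$.

### 1.1. Proof of the main result

Call a curve *recurrent* if it contains infinitely many points of the orbit. We must show that a dense orbit of unbounded height has no recurrent curve. The argument is by contradiction and has three steps.

#### 1.1.1. Growth of heights

We first prove that the heights $h_n$ of the points $x_n$ grow geometrically, with no exceptional times (Theorem 3.1). Consequently the sum of all heights up to time $n$ is dominated by its last few terms. The usual lower bound for the height of an image fails along certain curves, which might themselves be recurrent. However, a dense orbit visits these curves too rarely to affect the conclusion.

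#### 1.1.2. Collisions

Suppose that $x_n$ and $x_{n'}$, with $n<n'$, lie on the same recurrent curve. Two points of a surface typically have distinct reductions at every place, but two points of a curve often collide. We show that $x_n$ and $x_{n'}$ collide at a number of *distinct* places at least proportional to $h_{n'}$.

We then discard the places at which an intermediate point $x_j$ reduces into the indeterminacy set or acquires extra ramification. Times $j$ well before $n'$ account for few places because $h_j$ is small. At a collision place, trouble at a time just before $n'$ imposes a congruence on $x_n$, so these times account for few places as well. At a remaining place, the reduced orbit is periodic and avoids indeterminacy (Theorem 5.1).

#### 1.1.3. Dynamics near the cycle

The reduced cycle may still be critical. We show that its differential is nevertheless not nilpotent (Proposition 6.1). Otherwise the orbit would converge to a periodic orbit, and recurrence would force that orbit to lie on each critical curve visited by the cycle. Since $f$ does not shrink distances along these curves, the convergence is impossible. A single nonzero eigenvalue then suffices to reduce the problem to the classical Skolem–Mahler–Lech theorem (Theorem 6.2).

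### 1.2. Context and related work

Beyond the étale case, the conjecture is known for polynomial endomorphisms of the affine plane [Xie17, Xie23] and for skew-linear maps over a base map of degree at least two [GX20]. Recent work treats classes of split maps [XYZ26, Zha26], classes of regular polynomial endomorphisms [YZ26], and endomorphisms of $\mathbf G_m\times\mathbf A^1$ [GmA26]. Xie and Yang [XY25] treat returns of dense orbits to curves for projective endomorphisms, under a non-integrality condition on ratios of dynamical degrees. Each of these results requires the map to be a morphism or to have a special form. The only hypothesis on the map in Theorem 1.2 is the inequality $\lambda_2>\lambda_1$.

Several of our ingredients have earlier sources.

- Backward chains of recurrent curves play an important part in [Xie17].
- Benedetto, Ghioca, Kurlberg and Tucker [BGKT12] use Diophantine approximation to find primes at which orbits collide.
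- Gratton, Nguyen and Tucker [GNT13] produce primitive prime divisors in dimension one by playing the abc inequality against the sum of earlier heights. The count in §5 follows that pattern.
- Lower bounds for heights by means of Siu's inequality appear in work of Matsuzawa and Wang [MW22].
- The application of the Skolem–Mahler–Lech theorem to finite jets of an invertible germ is due to Arnold [Arn93].
- Descent from orbits of bounded height is due to Baker [Bak09] in dimension one and to Chatzidakis and Hrushovski [CH08] in general; see also [GV19]. We claim no novelty for this principle, and include a direct proof of the case we need.

### 1.3. Organization of the paper

- §2 collects standard facts about heights and elementary properties of recurrent curves.
- §3 proves the growth estimate for heights.
- §4 bounds from below the number of places at which two points of a curve collide.
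- §5 constructs a place of periodic reduction.
- §6 analyzes the dynamics at that place and proves Theorem 1.2.
- §7 deduces Theorems 1.3 and 1.1.

## 2. Heights, places and recurrent curves

This section fixes notation and records the background results used later. Varieties and curves are geometrically irreducible, and $H$ denotes a hyperplane class.

### 2.1. Heights and places

A *place* of $K=k(B)$ is a point $v\in B(k)$. For a closed subset $Z\subset\mathbf P^d_K$, we write $\overline Z$ for its closure in $\mathbf P^d\times B$ and $Z_v$ for the fiber of $\overline Z$ over $v$. The reduction of $y\in\mathbf P^d(K)$ at $v$ is denoted $y(v)$.

If $y$ is defined over a finite extension $K'=k(B')$, it is a map $B'\to\mathbf P^d$, and we set
$$
h(y):=1+\frac{\deg y^*H}{[K':K]}.
$$
The added $1$ lets us absorb additive constants. Parts (1)–(4) of the next statement are standard properties of heights [Lan83]. Part (5) follows from the Mordell conjecture for function fields, proved by Manin and Grauert; see [Sam66].

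**Proposition 2.1.** *The following hold, with constants $c$ independent of the points involved.*

1. *If $\phi:U\to U'$ is a morphism between locally closed subsets of projective spaces, then $h\circ\phi\le c\,h$. If $\phi$ has finite fibers, then also $h\le c\,(h\circ\phi)$.*
2. *Let $\pi,\phi$ be morphisms from a projective variety to projective space. If a positive multiple of $\phi^*H-2\pi^*H$ is linearly equivalent to an effective divisor $E$, then $h\circ\phi\ge 2\,h\circ\pi-c$ outside $E$.*
3. *If $\pi,\phi$ are nonconstant morphisms from a smooth projective curve to projective space, then $h(\phi(y))/h(\pi(y))\to\deg\phi^*H/\deg\pi^*H$ as $h(\pi(y))\to\infty$.*
4. *If $Z\subset\mathbf P^d_K$ is closed and $y\in\mathbf P^d(K)\setminus Z$, then $y(v)\in Z_v$ for at most $c\,h(y)$ places $v$.*
5. *The $K$-points of a smooth projective curve of genus at least two have bounded height.*

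For divisors $P,Q$ on birational models of a variety, we write $P\succeq Q$ if $P-Q$ is $\mathbf Q$-linearly equivalent to an effective divisor on a common resolution. Pullbacks by rational maps are taken on a resolution. The relation $\succeq$ is preserved under pullback by dominant rational maps.

The hypothesis of large topological degree enters only through the next lemma.

**Lemma 2.2.** *If $f$ has large topological degree, then $f^{q*}H\succeq 2H$ for some $q\geq 1$.*

*Proof.* Siu's criterion [Laz04, Theorem 2.2.15] says that a difference $P-Q$ of nef divisors on a surface is big if $P^2>2P\cdot Q$. For $P=f^{q*}H$ and $Q=2H$, the condition reads $\lambda_2^q\,H^2>4\,(f^{q*}H\cdot H)$. This holds for large $q$. $\square$

### 2.2. Recurrent curves

Fix an infinite well-defined orbit $(x_n)$. Its points are pairwise distinct. A recurrent curve $C$ is defined over any field of definition of the orbit. Its image $f(C):=\overline{f(C\setminus\operatorname{Ind}(f))}$ contains infinitely many $x_n$, so it is again a recurrent curve. In particular, $f$ does not contract $C$.

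**Lemma 2.3.** *If a well-defined orbit fails to have the Mordell–Lang property, then it is Zariski dense and has a recurrent curve.*

*Proof.* The property is clear for finite orbits and for orbits with no recurrent curve. Suppose that the orbit is infinite and not dense. Then there are finitely many recurrent curves, and each $x_n$ with $n$ large lies on exactly one of them. If $x_n\in C$, then $x_{n+1}\in f(C)$. So the curve containing $x_n$ is an eventually periodic function of $n$. A closed set either contains a given curve or meets it in a finite set, and the property follows. $\square$

**Lemma 2.4.** *Suppose that the orbit is Zariski dense and that $C$ is recurrent.*

1. *The set $\{n:x_n\in C\}$ contains no infinite arithmetic progression.*
2. *The gaps between its consecutive elements tend to infinity.*
3. *Let $\mathcal N$ be an infinite subset of it, and let $\ell\geq1$. After replacing $\mathcal N$ by an infinite subset, there are recurrent curves $C=C_0,C_1,\dots,C_\ell$ such that $f(C_i)=C_{i-1}$ and $x_{n-i}\in C_i$ for all $n\in\mathcal N$ and $1\le i\le\ell$.*

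*Proof.* A progression with difference $a$ would confine all but finitely many $x_n$ to $C\cup f(C)\cup\dots\cup f^{a-1}(C)$. This proves (1).

If a gap $a$ occurred infinitely often, then $C\cap f^a(C)$ would be infinite. Hence $f^a(C)=C$, contradicting (1). This proves (2).

The points $x_{n-1}$, $n\in\mathcal N$, lie in the closure of $f^{-1}(C)$, which is a proper closed subset of $X$. One of its components $C_1$ contains infinitely many of them, and then $f(C_1)=C$. Repeating this step gives (3). $\square$

## 3. A growth estimate

In this section and in §§5–6, the map $f$ and the point $x$ are as in Theorem 1.2, and the orbit is assumed to be Zariski dense. We embed $X$ in projective space and write $h_n:=h(x_n)$.

**Theorem 3.1.** *There exist $\kappa>0$ and $\rho>1$ such that*
$$
h_j\le\kappa\,\rho^{\,j-n}\,h_n\qquad\text{for all }0\le j\le n.
$$

*Proof.* The map $f$ has finite fibers away from $\operatorname{Ind}(f)$ and the finitely many contracted curves. Those curves are not recurrent. So Proposition 2.1(1) gives $c_0\in(0,1]$ such that
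$$
h_{n+1}\ge c_0h_n\qquad\text{for all }n. \tag{3.1}
$$
By Lemma 2.2 and Proposition 2.1(2), there are a proper closed subset $E\subset X$ and a constant $c_1$ such that
$$
h_{n+q}\ge 2h_n-c_1\qquad\text{whenever }x_n\notin E. \tag{3.2}
$$

Let $r$ be the number of curves in $E$, and fix $T\ge r$ with $2^{T-r}c_0^{qr}\ge3$. By Lemma 2.4(2), when $n$ is large, at most $r$ of the points $x_n,x_{n+q},\dots,x_{n+(T-1)q}$ lie in $E$. At those points we apply (3.1) $q$ times, and at the others we apply (3.2). This gives
$$
h_{n+Tq}\ge 3h_n-c_2
$$
for all large $n$, with $c_2$ independent of $n$.

Since the heights are unbounded, there is a large $n_0$ with $h_{n_0}\ge c_2$. The heights then at least double at each step of the progression $n_0+Tq\,\mathbf Z_{\ge0}$. Together with (3.1), this shows that $h_n\to\infty$. Hence $h_{n+Tq}\ge2h_n$ for all large $n$. Another application of (3.1) proves the theorem with $\rho=2^{1/(Tq)}$. $\square$

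## 4. Collisions

Here we count the places at which two points of a curve have the same reduction. It matters that places are counted without multiplicity and that both points are allowed to vary. For distinct $K$-points $t,t'$ of a projective curve, put
$$
\operatorname{Col}(t,t'):=\{v:t(v)=t'(v)\}.
$$

**Theorem 4.1.** *Let $g:Y\to Y_0$ be a morphism of degree at least three between smooth projective curves over $K$, where $Y$ has genus zero or one. There exist $c,c'>0$ such that*
$$
\#\operatorname{Col}(t,g(s))\ge c\,h(s)-c'h(t)
$$
*whenever $s\in Y(K)$, $t\in Y_0(K)$, $t\neq g(s)$, and $t$ is not a branch point of $g$.*

*Proof.* All implied constants are independent of $s$ and $t$. Fix a finite extension $K_1/K$ over which $Y$ becomes isomorphic to $\mathbf P^1$ or to an elliptic curve in Legendre form
$$
\eta^2=\xi(\xi-1)(\xi-\beta).
$$
Choose a finite set $S$ of places outside of which the following hold:

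- $K_1/K$ is unramified;
- both curves, and this isomorphism, have good reduction;
- $g$ extends to a finite morphism that is étale away from the closure of its branch locus.

Let $S_t$ consist of $S$ and the places at which $t$ reduces into the branch locus. Proposition 2.1 gives $\#S_t=O(h(t))$ and $h(z)=O(h(t))$ for each $z\in g^{-1}(t)$. The points of $g^{-1}(t)$ are defined over an extension of bounded degree that is unramified outside $S_t$. They have distinct reductions outside $S_t$.

We claim that there are an extension $K'/K$, unramified outside $S_t$, and an element $u\in K'$ with these two properties:

- **(a)** $h(s)=O(h(u)+h(t))$;
- **(b)** every place of $K'$ at which $u$ takes the value $0$, $1$ or $\infty$ lies over $S_t\cup\operatorname{Col}(t,g(s))$.

In genus zero, choose three distinct points $z_1,z_2,z_3\in g^{-1}(t)$. Let $u$ be the image of $s$ under the Möbius transformation sending them to $0,1,\infty$. The point $s$ can be recovered from $(u,z_1,z_2,z_3)$ by a fixed morphism, which gives (a). Outside $S_t$, the function $u$ takes one of the three values only where $s$ and some $z_i$ have the same reduction. At such a place $g(s)$ and $t$ collide, which gives (b).

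In genus one we use the halving argument familiar from Siegel's theorem. Choose $z\in g^{-1}(t)$ and a point $w$ with $2w=s-z$, and put $u=\xi(w)$. Multiplication by two is étale at places of good reduction, so adjoining $w$ introduces no ramification outside $S$. The identity $s=2w+z$ gives (a). If $u$ takes the value $0$, $1$ or $\infty$ at a place outside $S_t$, then $w$ reduces to a two-torsion point. Hence $s$ and $z$ have the same reduction, which gives (b). The claim is proved.

Let $\gamma$ and $\gamma'$ be the genera of $K$ and $K'$. If $u$ is nonconstant, the Riemann–Hurwitz formula, applied to $u$ and to $K'/K$, gives
$$
\deg u\le 2\gamma'-2+\#u^{-1}\{0,1,\infty\},\qquad 2\gamma'-2\le[K':K]\,(2\gamma-2+\#S_t).
$$
Dividing by $[K':K]$ and using (b), we obtain
$$
h(u)\le\#\operatorname{Col}(t,g(s))+O(h(t)).
$$
This inequality is trivial when $u$ is constant. Combining it with (a) finishes the proof. $\square$

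## 5. Periodic reduction: construction

From here through §6 we assume, for a contradiction, that some curve is recurrent. The goal of this section is a place at which the reduced orbit closes up without acquiring new singular behavior.

Let $\operatorname{Crit}(f)$ be the union of the curves along which the Jacobian of $f$ vanishes. Fix a nonempty finite set $\mathcal D$ of recurrent curves that includes every recurrent component of $\operatorname{Crit}(f)$. Put
$$
Z:=\operatorname{Ind}(f)\cup\operatorname{Crit}(f)\cup\bigcup_{D\in\mathcal D}D.
$$
Let $\Sigma\subset Z$ consist of

- the points of $\operatorname{Ind}(f)$;
- the singular points of the one-dimensional part of $Z$;
- the points of each $D\in\mathcal D$ at which $f|_D$ has zero derivative.

No recurrent curve is contracted, so $\Sigma$ is finite. Both $Z$ and $\Sigma$ are defined over $K$.

By spreading out, there is a finite set $S$ of places such that the following hold over $B\setminus S$.

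- **(S1)** $\overline X$ is smooth over $B$. The map $f$ extends to a morphism $\overline X\setminus\overline\Sigma\to\overline X$ that is étale outside $\overline Z$.
- **(S2)** The sets $\overline D\setminus\overline\Sigma$, for $D\in\mathcal D$, are pairwise disjoint and smooth over $B$. The derivative of $f$ along their fibers vanishes nowhere.

We consider only times $j$ so large that $x_j$ avoids $\Sigma$ and the non-recurrent curves of $Z$. Such a time is a *visit* if $x_j\in Z$. In that case $x_j$ lies on a unique $D\in\mathcal D$, called the *label* of the visit. Set
$$
Z^j:=\begin{cases}\Sigma&\text{if $j$ is a visit,}\\ Z&\text{otherwise.}\end{cases}
$$
Thus $x_j\notin Z^j$ for every $j$ under consideration. A place $v$ is *bad at time $j$* if $x_j(v)\in (Z^j)_v$.

A *loop* is a pair of visits $n<n'$ with the same label, such that the visits in $[n,n')$ have pairwise distinct labels. Loops with arbitrarily large $n$ exist: start at any time and wait for the first repeated label.

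**Theorem 5.1.** *There are a loop $(n,n')$ and a place $v\notin S$ such that $x_n(v)=x_{n'}(v)$ and $v$ is not bad at any time in $[n,n')$.*

*Proof.* Take a sequence of loops with a common label $C$ and with $n\to\infty$. We will pass to subsequences finitely many times, and all limits refer to this sequence. Lemma 2.4(2) gives $n'-n\to\infty$. Hence, by Theorem 3.1,
$$
h_n=o(h_{n'}). \tag{5.1}
$$
For large $n$, the points $x_n$ and $x_{n'}$ are smooth points of $C$. So they lift uniquely to $K$-points $t$ and $t'$ of the normalization $\widetilde C$.

*There are many collisions.* Choose $m$ with $\rho^m\ge3\kappa\deg C$. Apply Lemma 2.4(3) to the times $n'$ to obtain a recurrent curve $C_m$ containing the points $x_{n'-m}$. Let $g:\widetilde C_m\to\widetilde C$ be induced by $f^m$, and let $s$ be the lift of $x_{n'-m}$. Then $g(s)=t'$.

By Theorem 3.1 and Proposition 2.1(3),
$$
\frac{\rho^m}{\kappa}\le\lim\frac{h_{n'}}{h_{n'-m}}=\frac{\deg g\cdot\deg C}{\deg C_m}.
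$$
Therefore $\deg g\ge3$. The points $s$ have unbounded height, so $\widetilde C_m$ has genus at most one by Proposition 2.1(5).

Proposition 2.1(1) gives $h_{n'}=O(h(s))$ and $h(t)=O(h_n)$. Moreover, $t$ is not a branch point of $g$ once $n$ is large. Theorem 4.1 and (5.1) now provide $\epsilon>0$ such that
$$
\#\operatorname{Col}(t,t')\ge2\epsilon\,h_{n'} \tag{5.2}
$$
for all loops far enough along the sequence.

*Few places are bad at early times.* By Proposition 2.1(4), at most $c\,h_j$ places are bad at time $j$, where $c$ is independent of $j$. Fix $\ell$ so large that
$$
c\kappa\sum_{i>\ell}\rho^{-i}\le\epsilon.
$$
By Theorem 3.1, at most $\epsilon h_{n'}$ places are bad at some time in $[n,n'-\ell)$.

*Few collision places are bad at late times.* Apply Lemma 2.4(3) again, so that $x_{n'-i}$ lies on a fixed recurrent curve $C_i$ for each $1\le i\le\ell$. We may also assume that $Z^{n'-i}$ is a fixed set $W_i\in\{Z,\Sigma\}$. Since $x_{n'-i}\notin W_i$, the curve $C_i$ is not contained in $W_i$. Hence the preimage $F_i\subset\widetilde C_i$ of $W_i$ is finite.

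Let $g_i:\widetilde C_i\to\widetilde C$ be induced by $f^i$, and put
$$
F:=\bigcup_{i=1}^{\ell}g_i(F_i)\subset\widetilde C.
$$
This is a finite set independent of the loop. Choose a finite set $S'\supset S$, also independent of the loop, with two properties over $B\setminus S'$. First, the maps $g_i$ and the normalization maps of $C,C_1,\dots,C_\ell$ extend to the closures. Second, the preimage of $\overline{W_i}$ in the closure of $\widetilde C_i$ is $\overline{F_i}$.

Suppose that $v\in\operatorname{Col}(t,t')\setminus S'$ is bad at time $n'-i$. Then the lift of $x_{n'-i}$ reduces into $(F_i)_v$, and so
$$
t(v)=t'(v)\in F_v.
$$
For large $n$ we have $t\notin F$. By Proposition 2.1(4), the number of such places is therefore $O(h_n)$, which is $o(h_{n'})$ by (5.1).

Comparing these bounds with (5.2), we find at least
$$
\epsilon h_{n'}-o(h_{n'})-\#S'
$$
places in $\operatorname{Col}(t,t')\setminus S'$ that are not bad at any time in $[n,n')$. This number is eventually positive. At any such place, $x_n(v)=x_{n'}(v)$. $\square$

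## 6. Periodic reduction: local dynamics

We now study the orbit at the place just constructed. Fix $(n,n')$ and $v$ as in Theorem 5.1. Let $C$ be the label of the loop, and put $a:=n'-n$ and $p_j:=x_j(v)$.

By (S1), the map $f$ is regular at $p_n,\dots,p_{n'-1}$. Since $p_{n'}=p_n$, induction gives $p_{j+a}=p_j$ for all $j\ge n$.

Let $\mathcal O=k[[\tau]]$ be the completed local ring of $B$ at $v$. The completed local ring of $\overline X$ at $p_j$ is isomorphic to $\mathcal O[[z_1,z_2]]$. This identifies the set $U_j$ of points in $\overline X(\mathcal O)$ reducing to $p_j$ with $(\tau\mathcal O)^2$. The maps $f:U_j\to U_{j+1}$ are given by power series with coefficients in $\mathcal O$. Write
$$
\Lambda_j:T_{p_j}X_v\to T_{p_{j+1}}X_v
$$
for the differential of the reduced map. The return map $f^a:U_n\to U_n$ has reduced differential $\Lambda:=\Lambda_{n'-1}\cdots\Lambda_n$.

**Proposition 6.1.** *The linear map $\Lambda$ is not nilpotent.*

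**Theorem 6.2.** *Let $G\in\mathcal O[[z_1,z_2]]^2$ satisfy $G(0)\in(\tau\mathcal O)^2$, and suppose that $DG(0)$ is not nilpotent modulo $\tau$. Let $\phi\in\mathcal O[[z_1,z_2]]$ and $y\in(\tau\mathcal O)^2$. If $\phi(G^i(y))=0$ for infinitely many $i$, then this holds for all $i$ in an infinite arithmetic progression.*

We first explain why these two statements suffice.

*Proof of Theorem 1.2.* By Lemma 2.3, it is enough to contradict the standing assumption that a dense orbit has a recurrent curve.

Let $j\in[n,n')$ be a visit with label $D$. No other point $p_{j'}$ with $j'\in[n,n')$ lies on $D_v$. Indeed, if $j'$ is not a visit, then $p_{j'}\notin Z_v$. If $j'$ is a visit, then its label differs from $D$ and $p_{j'}\notin\Sigma_v$, so (S2) applies. Thus every later visit to $D$ is congruent to $j$ modulo $a$. Since $D$ is recurrent,
$$
x_{j+ia}\in D\quad\text{for infinitely many }i. \tag{6.1}
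$$

Take $j=n$ and $D=C$. By Proposition 6.1, we may apply Theorem 6.2 with $G=f^a$, with $y=x_n$, and with $\phi$ a local equation for $\overline C$. We conclude that $C$ contains $x_j$ for all $j$ in an infinite arithmetic progression. This contradicts Lemma 2.4(1). $\square$

### 6.1. A nonzero eigenvalue

*Proof of Proposition 6.1.* Given distinct points $y,y'\in U_j$, let $\nu\ge1$ be the largest integer with $y\equiv y'\pmod{\tau^\nu}$. Let $\delta(y,y')\in T_{p_j}X_v$ be the reduction of $\tau^{-\nu}(y-y')$. It is nonzero, and Taylor's formula gives
$$
f(y)-f(y')\equiv\tau^\nu\Lambda_j\,\delta(y,y')\pmod{\tau^{\nu+1}}. \tag{6.2}
$$
Suppose that $y$ and $y'$ both lie on $\overline D$, where $D\in\mathcal D$. Applying Taylor's formula to an equation for $\overline D$ shows that $\delta(y,y')$ is tangent to $D_v$.

Assume that $\Lambda$ is nilpotent. By (6.2), the map $f^{2a}$ is then a strict contraction of the complete metric space $U_n$. Its unique fixed point $y_n$ is fixed by $f^a$ and attracts every point of $U_n$. Put $y_j:=f^{j-n}(y_n)$, so that $x_{j+ia}\to y_j$ as $i\to\infty$.

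The derivation of (6.1) used only Theorem 5.1. Passing to the limit there, we find that
$$
y_j\in\overline D\quad\text{whenever $j\in[n,n')$ is a visit with label $D$.}
$$

The point $x_n$ is not periodic, so $x_n\ne y_n$. Suppose inductively that $x_j\ne y_j$ for some $j\in[n,n')$, and put $\delta_j:=\delta(x_j,y_j)$. If $j$ is not a visit, then $\Lambda_j$ is invertible by (S1). If $j$ is a visit with label $D$, then $\delta_j$ is tangent to $D_v$, and $\Lambda_j$ is injective on that tangent line by (S2). In both cases $\Lambda_j\delta_j\ne0$. So (6.2) gives $x_{j+1}\ne y_{j+1}$ and $\delta_{j+1}=\Lambda_j\delta_j$.

It follows that $\delta_{n'}=\Lambda\delta_n$ is nonzero. The points $x_n$, $x_{n'}$ and $y_{n'}=y_n$ all lie on $\overline C$. Hence $\delta_n$ and $\delta_{n'}$ both span the tangent line to $C_v$ at $p_n$. Therefore $\Lambda$ has a nonzero eigenvalue, a contradiction. $\square$

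### 6.2. Returns near a formal fixed point

We use the Skolem–Mahler–Lech theorem [Lec53] in the following form. Let $\Gamma\subset k^*$ be a torsion-free subgroup. Then a finite sum $\sum_{\gamma\in\Gamma}P_\gamma(i)\gamma^i$, with polynomials $P_\gamma$, either vanishes identically or vanishes for only finitely many integers $i\ge0$.

*Proof of Theorem 6.2.* Write $y_i:=G^i(y)$. We may assume that $\phi\ne0$ and that the $y_i$ are distinct, since the result is otherwise clear.

Let $\Gamma$ be the group generated by the nonzero eigenvalues of $DG(0)$ modulo $\tau$. Its torsion subgroup has finite order $r$. Replace $G$ by $G^r$ and $y$ by a suitable one of $y_0,\dots,y_{r-1}$. We may then assume that $\Gamma$ is torsion-free.

Let $\mathcal A=k[[\tau,z_1,z_2]]$, with maximal ideal $\mathfrak m$. Let $\Phi$ be the local $\mathcal O$-algebra endomorphism $\psi\mapsto\psi\circ G$. Its eigenvalues on $\mathcal A/\mathfrak m^N$ are products of its eigenvalues on $\mathfrak m/\mathfrak m^2$, so they lie in $\Gamma\cup\{0\}$.

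The image and kernel of a high power of $\Phi$ give a decomposition
$$
\mathcal A/\mathfrak m^N=\mathcal B_N\oplus\mathcal I_N.
$$
Here $\mathcal B_N$ is a subalgebra on which $\Phi$ is invertible, and $\mathcal I_N$ is an ideal on which $\Phi$ is nilpotent. These decompositions are compatible as $N$ varies. In the limit we obtain
$$
\mathcal A=\mathcal B\oplus\mathcal I,
$$
where $\mathcal B$ is a closed $\mathcal O$-subalgebra and $\mathcal I\subset\mathfrak m$ is an ideal. Both are preserved by $\Phi$, and $\Phi^i\psi\to0$ for every $\psi\in\mathcal I$.

We claim the following.

> $(*)$ If $\psi\in\mathcal B$ and $\psi(y_i)\to0$ along a subsequence, then $\psi(y_i)=0$ for all $i$.

To see this, fix $N$. Evaluation at $y$ maps $\mathfrak m^N$ into $\tau^N\mathcal O$. So each of the first $N$ coefficients of $\psi(y_i)=(\Phi^i\psi)(y)$ is a fixed linear function of the class of $\Phi^i\psi$ in $\mathcal B_N$. As a function of $i$, it is an exponential polynomial with bases in $\Gamma$. It has infinitely many zeros, so it vanishes identically. Since $N$ is arbitrary, $(*)$ follows.

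If $DG(0)$ is invertible modulo $\tau$, then $\mathcal B=\mathcal A$, and $(*)$ proves the theorem.

Otherwise exactly one of its two eigenvalues is zero. Then $\mathcal B\cap\mathfrak m$ and $\mathcal I$ map onto the two eigenlines in $\mathfrak m/(\mathfrak m^2+\tau\mathcal A)$. Choose $u\in\mathcal B\cap\mathfrak m$ and $w\in\mathcal I$ lifting generators of these lines. Then
$$
\mathcal A=\mathcal O[[u,w]]=\mathcal O[[u]]\oplus w\mathcal A.
$$
The two summands are contained in $\mathcal B$ and $\mathcal I$ respectively, so they are equal to $\mathcal B$ and $\mathcal I$. In these coordinates, therefore,
$$
G(u,w)=(G_1(u),\,w\,G_2(u,w)).
$$
Writing $y_i=(u_i,w_i)$, we also have $w_i\to0$.

If $w$ divides $\phi$ and some $w_i$ vanishes, then $\phi(y_i)=0$ for all large $i$, and we are done. If no $w_i$ vanishes, we may divide $\phi$ by the largest possible power of $w$. So we may assume that $\phi_0(u):=\phi(u,0)$ is not zero.

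Along the indices with $\phi(y_i)=0$, we have $\phi_0(u_i)\in w_i\mathcal O$, and hence $\phi_0(u_i)\to0$. By $(*)$, we get $\phi_0(u_i)=0$ for all $i$. The Weierstrass preparation theorem shows that a nonzero series in one variable over $\mathcal O$ has only finitely many zeros in $\tau\mathcal O$. Thus the $G_1$-orbit $(u_i)$ is eventually periodic.

Choose an infinite arithmetic progression on which $u_i$ has a constant value $u_*$ and which contains infinitely many zeros of $\phi(y_i)$. The series $\phi(u_*,w)$ then has infinitely many distinct zeros in $\tau\mathcal O$, so it vanishes identically. Hence $\phi(y_i)=0$ throughout this progression. $\square$

## 7. Descent

This section proves Theorem 1.3, of which Theorem 1.1 is an immediate consequence. Suppose that the orbit of $x\in X(\mathbf C)$ fails to have the Mordell–Lang property. By Lemma 2.3, it is dense and has a recurrent curve.

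Put $k=\overline{\mathbf Q}$. Let $L\subset\mathbf C$ be a finitely generated extension of $k$ over which $X\subset\mathbf P^d$, $f$ and $x$ are defined. There is nothing to prove if $L=k$. Otherwise choose a transcendence basis $t_1,\dots,t_s$ of $L/k$. In this section $B$ denotes the normalization of $(\mathbf P^1)^s$ in $L$, and closures are taken in $\mathbf P^d\times B$.

### 7.1. A parameter space for the orbit

**Lemma 7.1.** *The subvarieties $\overline{x_n}\subset\mathbf P^d\times B$ have bounded degree.*

*Proof.* Let $\eta_i$ be the pullback to $B$ of a point in the $i$-th factor $\mathbf P^1$. The sum $\eta:=\sum\eta_i$ is ample.

Let $k_i\subset\mathbf C$ be the algebraic closure of $k(t_j:j\ne i)$. Then $k_iL$ is the function field of a curve over $k_i$. By Theorem 1.2(2), the orbit has bounded height over this field. The degree of $x_n$ on that curve is a fixed positive multiple of
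$$
\overline{x_n}\cdot H\cdot\prod_{j\ne i}\eta_j .
$$
Summing over $i$ shows that $\overline{x_n}\cdot H\cdot\eta^{s-1}$ is bounded.

Put $d_j:=\overline{x_n}\cdot H^j\cdot\eta^{s-j}$. The number $d_0>0$ is independent of $n$, and $d_1$ is bounded. The Khovanskii–Teissier inequalities [Laz04, §1.6] give $d_0^{\,j-1}d_j\le d_1^{\,j}$. So all the $d_j$ are bounded. $\square$

The points of $X(L)$ whose closures satisfy this degree bound form a constructible subset $T$ of a Chow variety over $k$. The relation "$y\notin\operatorname{Ind}(f)$ and $f(y)=y'$" is constructible on $T\times T$.

Let $M$ be an irreducible closed subset of the Chow variety in which $T\cap M$ is dense. It carries a rational evaluation map $e_M:M_L\dashrightarrow X$, which sends a general $k$-point of $M$ to the $L$-point that it parametrizes. We say that $M$ *covers* if $e_M$ is dominant. Equivalently, the cycles parametrized by $M$ cover $\overline X$.

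**Lemma 7.2.** *There are a covering component $M$ of the closure of $\{x_n\}$ in the Chow variety, a dominant rational map $\sigma:M\dashrightarrow M$ over $k$, and an integer $r\ge1$ such that $e_M\circ\sigma=f^r\circ e_M$.*

*Proof.* Some component covers, because the orbit is dense in $X$. Let $M$ be a covering component of maximal dimension. This dimension is positive.

Consider the closure of the set of pairs $(x_{n-1},x_n)$ with $n\geq 1$ and $x_n\in M$. One of its components dominates $M$. A dense open subset of that component lies in the graph of $f$ on $T$. Since the characteristic is zero, the component is the graph of a dominant rational map $\sigma':M'\dashrightarrow M$, and
$$
e_M\circ\sigma'=f\circ e_{M'}.
$$
Hence $M'$ covers and $\dim M'\ge\dim M$. By maximality, $M'$ is itself a covering component of maximal dimension.

Repeating this construction, we eventually meet some component twice. Composing the maps around the resulting cycle proves the lemma. $\square$

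### 7.2. Rigidity

It remains to show that this parameter space is a model of $X$.

**Proposition 7.3.** *The map $e:=e_M$ in Lemma 7.2 is birational.*

*Proof.* Replace $f$ by $f^r$, which still has large topological degree. Let $B^\circ\subset B$ be a dense open set such that the following hold for each $b\in B^\circ(k)$:

- the specializations $f_b:X_b\dashrightarrow X_b$ and $e_b:M\dashrightarrow X_b$ are dominant;
- $e_b\circ\sigma=f_b\circ e_b$;
- $f_b^{q*}H\succeq2H$, with $q$ as in Lemma 2.2.

Distinct general points of $M$ parametrize distinct rational sections over $B$. So there are $b_1,\dots,b_N\in B^\circ(k)$ for which $(e_{b_1},\dots,e_{b_N})$ is generically finite onto its image. Indeed, as long as the general fiber has positive dimension, adding a general point $b$ lowers that dimension.

The divisor $A':=\sum e_{b_i}^*H$ is therefore big, and $\sigma^{q*}A'\succeq2A'$. Let $A$ be ample on $M$. Each of $A$ and $A'$ dominates a positive multiple of the other, so there is a rational $c>0$ with
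$$
\sigma^{qj*}A\succeq c\,2^jA\qquad\text{for all }j\ge0. \tag{7.1}
$$

Choose a dense open set $W\subset M\times B^\circ$, lying over $T\cap M$, on which evaluation is a smooth morphism to $\overline X$. Suppose that $e$ is not birational. Then this morphism is not injective. So there are $(m,b),(m',b)\in W$ with $m\ne m'$ and $e_b(m)=e_b(m')$.

Choose a smooth projective curve $B_0\to B$ passing through $b$ and through a point at which the sections $m$ and $m'$ are defined and differ. A subscript $0$ denotes base change to $B_0$. The fiber product
$$
J:=W_0\times_{\overline X_0}W_0\subset M\times M\times B_0
$$
is equidimensional, of dimension $p$ say. Each of its components dominates $M\times B_0$ under both projections. Let $I$ be the closure of a component through a point above $(m,m',b)$. The sections $m$ and $m'$ agree at only finitely many points of $B_0$. Hence the projection $I\to M\times M$ is generically finite onto its image.

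On $M\times M\times B_0$, let $P$ be the sum of the pullbacks of $A$ from the first two factors. Let $Q$ be the pullback of a point of $B_0$. The restriction $P|_I$ is big, so it dominates a positive multiple of $Q|_I$.

Put $\theta:=\sigma^q\times\sigma^q\times\operatorname{id}$, and let $P_j$ be the nef divisor $\theta^{j*}P$ on a resolution of $I$. Since $I$ dominates both copies of $M$, (7.1) gives
$$
P_j\succeq c\,2^jP\succeq c'\,2^jQ, \tag{7.2}
$$
where $c'>0$ is independent of $j$.

In particular $P_j$ is big, so the image $I_j:=\theta^j(I)$ has dimension $p$. The identities $e_b\circ\sigma=f_b\circ e_b$ show that a general point of $I_j$ lies in $J$. Hence each $I_j$ is the closure of one of the finitely many components of $J$.

Intersect (7.2) with $P_j^{p-1}$ and apply the projection formula. This gives
$$
P^p\cdot I_j\ge c'\,2^j\,(P^{p-1}\cdot Q\cdot I_j).
$$
The intersection number on the right is a positive integer, because $P$ is nef and big on $I_j$ and $I_j$ dominates $B_0$. The left side takes only finitely many values. For large $j$ this is a contradiction. $\square$

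*Proof of Theorem 1.3.* By Lemma 7.2 and Proposition 7.3, the variety $M$ is a surface over $\overline{\mathbf Q}$, and $e$ birationally conjugates $\sigma$ to $f^r$. The $\overline{\mathbf Q}$-points of $M$ that parametrize points of the orbit are dense in $M$. Any sufficiently general one of them is sent by $e$ to the corresponding point of the orbit. $\square$
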